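\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath, amssymb, amsthm, mathtools, dsfont}
\usepackage[margin=2cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ind}{\mathds{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
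\DeclareMathOperator{\Dom}{Dom}

\begin{document}

\title{A Dimension-Free Weak-Type Estimate for the Maximal Gaussian Riesz Transform and Related Obstacle Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the vector Riesz transform of the Ornstein--Uhlenbeck operator on $\R^n$, truncated outside Euclidean balls. We prove that the supremum of these truncations is of weak type $(1,1)$ for the standard Gaussian measure, with a constant independent of $n$. This answers a question of Guti\'errez and Manfredi. The proof has two steps. We first use an obstacle problem to bound the directional second moments of the logarithmic gradient of the Mehler kernel, at all time scales and in all directions, outside a small set. These moments are integrals of nonnegative functions, so the bounds survive any truncation. We then use them to compare truncation in space with truncation in time. The comparison also gives dimension-free $L^p$ bounds for $1<p<\infty$. An example in the plane shows that the weak-type bound does not hold uniformly over anisotropic Gaussian measures.
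\end{abstract}

\noindent\textbf{Keywords}: Gaussian Riesz transforms, maximal truncations, dimension-free estimates, weak type $(1,1)$, obstacle problems, penalization.

\smallskip\noindent\textbf{AMS classification}: 42B20, 42B25, 47D07, 35R35, 60H07.

\section{Introduction}
The Riesz transform of the Ornstein--Uhlenbeck operator is the basic singular integral of Gaussian analysis. Its $L^p$ norms have been known to be bounded uniformly in the dimension since the work of Meyer, and the same was recently shown for its weak-type $(1,1)$ norm. The pointwise convergence of the singular integral is governed by a larger operator, the supremum of its truncations. Guti\'errez and Manfredi \cite[Section 5.7]{GM} observe that the obstacle argument for the transform does not apply to this operator, and they leave a dimension-free weak-type bound for it as a separate question.

We answer that question. We show that the maximal Gaussian Riesz transform is of weak type $(1,1)$ with an absolute constant, and bounded on $L^p$ with a constant depending only on $p\in(1,\infty)$. We also show that the weak-type bound depends on the isotropy of the measure, unlike the bound for the untruncated transform.

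\paragraph{Our Framework.}
Let $\gamma$ be the standard Gaussian measure on $\R^n$, let $L=-\Delta+x\cdot\nabla$, and let $M_t(x,y)$ be the kernel of $T_t=e^{-tL}$ with respect to $\gamma$. Off the diagonal, the Riesz transform $\cR=\nabla L^{-1/2}$ has the $\R^n$-valued kernel
\[
K(x,y)=\frac1{\sqrt\pi}\int_0^\infty\nabla_xM_t(x,y)\,\frac{\mathrm{d}t}{\sqrt t}.
\]
Its truncations and its maximal truncation are
\begin{equation}\label{eq:def}
\cR_\varepsilon f(x):=\int_{|x-y|>\varepsilon}K(x,y)f(y)\dd\gamma(y),\qquad
\cR_*f(x):=\sup_{\varepsilon>0}|\cR_\varepsilon f(x)|,
\end{equation}
where $|\cdot|$ is the Euclidean norm. Our main result is the inequality
\begin{equation}\label{eq:main}
\gamma\{\cR_*f>\lambda\}\le\frac C\lambda\,\|f\|_{L^1(\gamma)},\qquad \lambda>0,
\end{equation}
with $C$ independent of $n$. The normalization $e^{-|x|^2}$ of the Gaussian density differs from ours by a dilation, which does not affect the statement.

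\paragraph{Literature Overview.}
The one-dimensional transform is studied in \cite{Mu}, and dimension-free $L^p$ bounds for $\cR$ are proved in \cite{Me} and \cite{Pi}. Weak-type estimates in higher dimensions, including maximal truncations, go back to \cite{FGS}, with constants depending on $n$. Dimension-free endpoint estimates begin with \cite{OSS}, where an obstacle problem for the fractional Laplacian and a Lewy--Stampacchia inequality give the weak-type bound for the Euclidean vector Riesz transform. This method is applied to $\cR$ in \cite{GM} and to $\nabla^2L^{-1}$ in \cite{CCLZ}. It is developed for general positive semigroups in \cite{BHV}, where the decomposition is traced back to \cite{BS}. These arguments use the locality of the gradient, which truncation destroys.

For the Euclidean maximal Riesz transform, dimension-free $L^p$ bounds are obtained in \cite{KW} and \cite{LMZ}. They rest on a factorization of each truncation into the full transform and a radial convolution, and no such factorization is available for \eqref{eq:def}. The work closest to ours in technique is \cite{SS}, which estimates semigroup averages of the solution of an obstacle problem on its contact set in order to bound the heat maximal function. A dimension-free weak-type bound for the Ornstein--Uhlenbeck maximal function is proved in \cite{Leb}; we do not need it. The positivity property of the Mehler kernel that we use is the one behind the lower bound on $\nabla^2\log T_tf$ in \cite{EL}.

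\paragraph{Our Methods and Results.}
The main difficulty is that the length of $\nabla_x\log M_t$ is typically of order $\sqrt n$, so absolute values cannot be moved inside the integral. We therefore fix a unit vector $v$ before taking absolute values, and use the identity
\[
\int\big(v\cdot\nabla_x\log M_t\big)^2M_t(x,y)f(y)\dd\gamma(y)=\partial_v^2T_tf(x)+\frac{T_tf(x)}{e^{2t}-1}.
\]
For $f\ge0$ the left-hand side can only decrease when the domain of integration shrinks. The right-hand side is controlled for all $v$ at once by a Hessian.

In the first part of the paper we bound these second moments. We write $f=g+L^{1/2}u$, where $0\le g\le\lambda$ and $u\ge0$ vanishes outside a set of measure at most $\|f\|_1/\lambda$ (Theorem \ref{thm:obstacle}). We show that suitable time averages of $T_tu$, counted only where they are at most a multiple of $\lambda$, have summable $L^1$ norms over all dyadic scales (Lemma \ref{lem:sum}). This allows us to apply the weak-type estimate for the Hessian at every scale and to add up the exceptional sets (Proposition \ref{prop:der}). The resulting bounds for $f$ are collected in Theorem \ref{thm:moments}.

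In the second part we compare the condition $|x-y|>\varepsilon$ with a condition on $t$. For short times the two agree up to a bounded number of dyadic scales (Proposition \ref{prop:short}). For times beyond $\log n$ they are unrelated, but there every truncation can be controlled (Proposition \ref{prop:long}). In between, a loss growing with $n$ is avoided by using the concentration of $\gamma$ near a sphere (Proposition \ref{prop:mid}). This gives \eqref{eq:main} (Theorem \ref{thm:main}) and the $L^p$ bounds (Theorem \ref{thm:Lp}).

In Section \ref{sec:example} we consider the Gaussian measure on $\R^2$ with covariance $\operatorname{diag}(1,1/\omega)$, and show that the corresponding weak-type constant is at least $c\log\omega$.

\section{Gaussian Framework}
This section fixes the notation and introduces the quantities that will control $\cR_*$. Throughout, $C$ and $c$ are positive absolute constants that may change from line to line, and $C_p$ depends only on $p$. All $L^p$ norms refer to $\gamma$, and matrices carry the Hilbert--Schmidt norm. The letter $v$ always denotes a unit vector, $Z$ is a standard Gaussian vector in $\R^n$, and $\D:=\{2^k:k\in\mathbb Z\}$.

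\subsection{The Ornstein--Uhlenbeck Semigroup}

\begin{definition}[Mehler Kernel and Score]
For $t>0$ put $\rho:=e^{-t}$, $\sigma:=\sqrt{1-\rho^2}$ and $\kappa_t:=\rho^2/\sigma^2\le1/(2t)$. The \emph{Mehler kernel} is
\begin{equation}\label{eq:mehler}
M_t(x,y):=\sigma^{-n}\exp\Big(\frac{|y|^2}2-\frac{|y-\rho x|^2}{2\sigma^2}\Big)=\sigma^{-n}\exp\Big(\frac{|x|^2}2-\frac{|x-\rho y|^2}{2\sigma^2}\Big),
\end{equation}
and its \emph{score} is $S_t(x,y):=\nabla_x\log M_t(x,y)=\rho\sigma^{-2}(y-\rho x)$.
\end{definition}

The two expressions in \eqref{eq:mehler} describe two probability measures:
\begin{align}
&\text{under }M_t(x,y)\dd\gamma(y):&& y=\rho x+\sigma Z,&& S_t=\sqrt{\kappa_t}\,Z,\label{eq:lawy}\\
&\text{under }M_t(x,y)\dd\gamma(x):&& x=\rho y+\sigma Z,&& S_t=\rho y-\rho\sqrt{\kappa_t}\,Z.\label{eq:lawx}
\end{align}

We use the following standard facts (see, e.g., \cite{Bo}). The operator $L$ is self-adjoint on $L^2$, with compact resolvent and spectrum $\{0,1,2,\dots\}$. Its kernel consists of the constants, on which we let $L^{-1/2}$ vanish. We have $\Dom(L^{1/2})=W^{1,2}(\gamma)$ and $\Dom(L)=W^{2,2}(\gamma)$. Writing $\bar h:=\int h\dd\gamma$,
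\begin{equation}\label{eq:facts}
\|\nabla h\|_2=\|L^{1/2}h\|_2,\qquad\|\nabla^2h\|_2\le\|Lh\|_2,\qquad\|T_th-\bar h\|_2\le e^{-t}\|h\|_2,\qquad\nabla T_th=e^{-t}T_t\nabla h .
\end{equation}
By the maximal theorem for symmetric Markov semigroups \cite[Chapter III]{St}, the function $T_*h:=\sup_{t>0}T_t|h|$ satisfies
\begin{equation}\label{eq:stein}
\|T_*h\|_p\le C_p\|h\|_p,\qquad1<p<\infty.
\end{equation}
The Poisson semigroup is the Markov semigroup
\begin{equation}\label{eq:poisson}
P_sh:=e^{-sL^{1/2}}h=\frac s{2\sqrt\pi}\int_0^\infty e^{-s^2/4t}\,T_th\,\frac{\mathrm{d}t}{t^{3/2}} .
\end{equation}
By \eqref{eq:facts}, it satisfies $|\nabla P_sh|\le T_*|\nabla h|$.

\subsection{Directional Moments}

\begin{definition}[Directional Moments and Maximal Quantities]
For $0\le h\in L^2$ set
\[
D_t^vh(x):=\int|v\cdot S_t|\,M_t\,h(y)\dd\gamma(y),\qquad Q_t^vh(x):=\int(v\cdot S_t)^2M_t\,h(y)\dd\gamma(y).
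\]
For bounded $f\ge0$ set
\begin{gather*}
\cA f:=\sup_{\tau>0}\int_\tau^{2\tau}T_tf\,\frac{\mathrm{d}t}t,\qquad
\cD f:=\sup_{\tau>0,\,v}\int_\tau^{2\tau}D^v_tf\,\frac{\mathrm{d}t}{\sqrt t},\qquad
\cQ f:=\sup_{\tau>0,\,v}\int_\tau^{2\tau}Q^v_tf\dd t,\\
\cH f:=\sup_v\int_1^\infty Q^v_tf\dd t,\qquad
\cT f:=\sup_{\tau>0}\Big|\int_\tau^\infty\nabla T_tf\,\frac{\mathrm{d}t}{\sqrt t}\Big|.
\end{gather*}
\end{definition}

Restricting $\tau$ to $\D$ changes $\cA f$, $\cD f$ and $\cQ f$ by at most a factor $2$. The next lemma relates the moments to derivatives of $T_th$.

\begin{lemma}[Moment Inequalities]\label{lem:moments}
Let $0\le h\in L^2$ and $1<q<\infty$. Then
\begin{gather}
Q_t^vh=\partial_v^2T_th+\kappa_tT_th,\label{eq:Q}\\
|\partial_vT_th|\le D_t^vh\le\big(T_th\;Q_t^vh\big)^{1/2},\qquad D_t^vh\le C_q\sqrt{\kappa_t}\,\big(T_t(h^q)\big)^{1/q}.\label{eq:D}
\end{gather}
If $f\ge0$ is bounded, then $\cD f\le(\cA f\,\cQ f)^{1/2}$. Moreover, for every $x$ and every Borel set $\mathcal E\subset[1,\infty)\times\R^n$, which may depend on $x$,
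\begin{equation}\label{eq:CS}
\Big|\iint_{\mathcal E}S_tM_t\,f(y)\dd\gamma(y)\frac{\mathrm{d}t}{\sqrt t}\Big|^2\le\cH f(x)\iint_{\mathcal E}M_t\,f(y)\dd\gamma(y)\frac{\mathrm{d}t}t .
\end{equation}
\end{lemma}

\begin{proof}
For fixed $t$ and for $x$ in a bounded set, $M_t$ and its $x$-derivatives are bounded in $y$, so we may differentiate under the integral sign. Since $\nabla_xM_t=S_tM_t$ and $\nabla_x^2M_t=(S_t\otimes S_t-\kappa_tI)M_t$, we obtain \eqref{eq:Q} and the first inequality in \eqref{eq:D}. The last inequality in \eqref{eq:D} follows from H\"older's inequality and \eqref{eq:lawy}, because $v\cdot Z$ is a standard real Gaussian variable. The remaining claims follow from the Cauchy--Schwarz inequality. In \eqref{eq:CS} we apply it after taking the scalar product with a unit vector in the direction of the integral.
\end{proof}

The quantity $\cD f$ lets us replace a sharp cutoff in time by a smooth one.

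\begin{lemma}[Smooth Time Truncations]\label{lem:smooth}
If $f\ge0$ is bounded, then almost everywhere
\[
\cT f\le\sqrt\pi\,\sup_{\tau\in\D}\big|\nabla P_{\sqrt\tau}L^{-1/2}f\big|+C\,\cD f .
\]
\end{lemma}

\begin{proof}
For $z>0$ we have $\int_0^\infty e^{-\tau/4t}e^{-tz}t^{-1/2}\dd t=\sqrt{\pi/z}\,e^{-\sqrt{\tau z}}$. Hence
\[
\sqrt\pi\,\nabla P_{\sqrt\tau}L^{-1/2}f=\int_0^\infty e^{-\tau/4t}\,\nabla T_tf\,\frac{\mathrm{d}t}{\sqrt t}.
\]
On $[2^j\tau,2^{j+1}\tau]$ we have $|e^{-\tau/4t}-\ind_{\{t>\tau\}}|\le C2^{-|j|}$. Testing against $v$ and summing over $j\in\mathbb Z$, we see that the integral above differs from $\int_\tau^\infty\nabla T_tf\,t^{-1/2}\dd t$ by at most $C\,\cD f$. Passing from $\tau\in\D$ to an arbitrary $\tau>0$ costs one more term $\cD f$.
\end{proof}

\section{The Obstacle Problem and its Penalization}
The results of this section are known, and we include their short proofs to make the paper self-contained. Here $B$ denotes either $L^{1/2}$ or $L$.

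\subsection{The Decomposition}
Decompositions of the following kind appear in \cite{BS,OSS,GM,BHV}. We use the penalization method of \cite{BL}. The uniform bound on the penalty is of Lewy--Stampacchia type \cite{LS}, and we obtain it from the shifted mild formulation, as in \cite[Theorem 6.2]{BF}.

\begin{theorem}[Obstacle Decomposition]\label{thm:obstacle}
Let $0\le f\in L^2$ and $\lambda>\|f\|_1$. Then $f=g+Bu$, where $u\in\Dom(B)$ and
\[
u\ge0,\qquad0\le g\le\lambda,\qquad g=\lambda\ \text{ a.e.\ on }\Omega:=\{u>0\},\qquad\|g\|_1=\|f\|_1 .
\]
In particular, $\gamma(\Omega)\le\|f\|_1/\lambda$ and $\|g\|_2^2\le\lambda\|f\|_1$.
\end{theorem}

\begin{proof}
\emph{Step 1: The penalized equation.} For $0<\delta\le1$ consider, on $\Dom(B^{1/2})$, the continuous convex functional
\[
h\longmapsto\tfrac12\|B^{1/2}h\|_2^2+\int(\lambda-f)h\dd\gamma+\frac1{2\delta}\|h^-\|_2^2 .
\]
Since $\|h-\bar h\|_2\le\|B^{1/2}h\|_2$, it is bounded below by
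\[
\tfrac12\|B^{1/2}h\|_2^2-\|f\|_2\|B^{1/2}h\|_2+(\lambda-\|f\|_1)\bar h+\frac{\min(\bar h,0)^2}{2\delta}.
\]
It is therefore coercive and has a minimizer $u_\delta$. The Euler--Lagrange equation shows that $u_\delta\in\Dom(B)$ and $Bu_\delta=f-\lambda+u_\delta^-/\delta$.

\emph{Step 2: The uniform bound.} Adding $u_\delta/\delta$ to both sides and inverting $B+1/\delta$ gives
\[
u_\delta=\int_0^\infty e^{-s/\delta}e^{-sB}\Big[f-\lambda+\frac{u_\delta^+}\delta\Big]\dd s\ge-\lambda\delta .
\]
Thus $g_\delta:=f-Bu_\delta=\lambda-u_\delta^-/\delta$ takes values in $[0,\lambda]$, equals $\lambda$ on $\{u_\delta\ge0\}$, and has integral $\|f\|_1$.

\emph{Step 3: The limit.} The functions $Bu_\delta$ are bounded in $L^2$, so the family $u_\delta-\bar u_\delta$ is relatively compact in $L^2$. The set $\{u_\delta<0\}$ has measure at least $1-\|f\|_1/\lambda>0$, and on it $\bar u_\delta\le|u_\delta-\bar u_\delta|$. Hence the means $\bar u_\delta\ge-\lambda$ are bounded. Along a sequence $\delta\to0$ we therefore have $u_\delta\to u\ge0$ strongly and $g_\delta\to g$ weakly in $L^2$. The graph of $B$ is weakly closed, so $Bu=f-g$. The bounds on $g_\delta$ and its integral pass to the limit. So does the identity $\int u_\delta^+(\lambda-g_\delta)\dd\gamma=0$, which gives $g=\lambda$ on $\Omega$.
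\end{proof}

\subsection{The Hessian Estimate}
Recall that the first and second derivatives of a $W^{2,2}_{\mathrm{loc}}$ function vanish almost everywhere on its zero set. This yields the second-order weak-type estimate of \cite[Theorem 3.3]{CCLZ}.

\begin{corollary}[Weak-Type Bound for the Hessian]\label{cor:hessian}
For $h\in\Dom(L)$ and $\mu>0$ we have $\gamma\{|\nabla^2h|>\mu\}\le2\|Lh\|_1/\mu$.
\end{corollary}

\begin{proof}
We may assume $\mu>\|Lh\|_1$. Theorem \ref{thm:obstacle}, with $B=L$ and level $\mu$, gives $(Lh)^\pm=g_\pm+Lu_\pm$. The function $h_0:=h-u_++u_-$ satisfies $\|\nabla^2h_0\|_2^2\le\|g_+-g_-\|_2^2\le\mu\|Lh\|_1$. Moreover, $\nabla^2h=\nabla^2h_0$ almost everywhere outside $\{u_+>0\}\cup\{u_->0\}$, a set of measure at most $\|Lh\|_1/\mu$. Chebyshev's inequality completes the proof.
\end{proof}

\section{Estimates on the Contact Set}
We now bound all the maximal quantities of Section 2 outside one exceptional set. We treat $u$ first and then transfer the bounds to $f$.

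\begin{assumption}[Normalized Data]\label{ass:data}
The function $f\ge0$ is bounded, $\|f\|_1=1$, and $\lambda\ge2$. We write $f=g+L^{1/2}u$ and $\Omega=\{u>0\}$ as in Theorem \ref{thm:obstacle}.
\end{assumption}

\subsection{Time Averages of the Potential}
For $\tau\in\D$ define
\[
V_\tau:=\tau\int_0^\infty(t+\tau)^{-5/2}\,T_tu\dd t\ge0 .
\]
The following lemma controls these averages over all scales, including on $\Omega$.

\begin{lemma}[Summability over Scales]\label{lem:sum}
Let Assumption \ref{ass:data} hold. There is an absolute constant $C_0$ such that, almost everywhere on $\Omega^c$,
\begin{equation}\label{eq:contact}
\int_0^\infty T_tu\,\frac{\mathrm{d}t}{t^{3/2}}\le2\sqrt\pi\,g\le2\sqrt\pi\,\lambda,\qquad\sum_{\tau\in\D}V_\tau\le C_0\,g\le C_0\lambda .
\end{equation}
Moreover, the numbers $m_\tau:=\int V_\tau\ind_{\{V_\tau\le2C_0\lambda\}}\dd\gamma$ satisfy $\sum_{\tau\in\D}m_\tau\le C$.
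\end{lemma}

\begin{proof}
As $s\downarrow0$ we have $(P_su-u)/s\to g-f$ in $L^2$. On $\Omega^c$, by \eqref{eq:poisson}, this quotient increases to $(2\sqrt\pi)^{-1}\int_0^\infty T_tu\,t^{-3/2}\dd t$. This proves the first bound in \eqref{eq:contact}. The second follows from
\begin{equation}\label{eq:dyadic}
\sum_{\tau'\in\D,\ \tau'\ge\tau}\tau'(t+\tau')^{-5/2}\le C(t+\tau)^{-3/2}
\end{equation}
on letting $\tau\to0$.

To treat $\Omega$, note that $\partial_sP_su=P_s(g-f)\le\lambda$ almost everywhere in $\R^n$. Differentiating \eqref{eq:poisson} at $s=\sqrt\tau$, we get
\[
\int_0^\infty\Big(1-\frac\tau{2t}\Big)e^{-\tau/4t}\,t^{-3/2}\,T_tu\dd t\le2\sqrt\pi\,\lambda .
\]
The weight in this integral is at least $ct^{-3/2}$ for $t\ge\tau$, and at least $-C\tau^{-3/2}$ for $t<\tau$. Since $\tau^{-3/2}\int_0^\tau T_tu\dd t\le CV_\tau$, it follows that $\int_\tau^\infty t^{-3/2}T_tu\dd t\le C(\lambda+V_\tau)$. By \eqref{eq:dyadic},
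\[
\sum_{\tau'\in\D,\ \tau'\ge\tau}V_{\tau'}\le C(\lambda+V_\tau)\qquad\text{a.e., for every }\tau\in\D .
\]
Fix a point $x$ where all these inequalities hold. Given finitely many $\tau$ with $V_\tau(x)\le2C_0\lambda$, apply the inequality with the smallest of them. This shows that $\sum_\tau V_\tau\ind_{\{V_\tau\le2C_0\lambda\}}\le C\lambda$. On $\Omega$ we have $\lambda=g$, so by \eqref{eq:contact} this sum is at most $Cg$ almost everywhere in $\R^n$. It remains to integrate.
\end{proof}

\subsection{Derivatives of the Potential}
We apply the Hessian estimate to a concave truncation of each $V_\tau$.

\begin{proposition}[Derivative Bounds at All Scales]\label{prop:der}
Let Assumption \ref{ass:data} hold. There is a set $E_0\supset\Omega$ with $\gamma(E_0)\le C/\lambda$ outside which \eqref{eq:contact} holds and, for all $\tau\in\D$ and all $v$,
\begin{equation}\label{eq:der}
\int_\tau^{2\tau}|\partial_vT_tu|\dd t\le C\lambda\,\tau,\qquad\int_\tau^{2\tau}|\partial^2_vT_tu|\dd t\le C\lambda\,\tau^{1/2}.
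\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: Regularity.} Since $\|LT_tu\|_2\le t^{-1/2}\|L^{1/2}u\|_2$, the integral defining $V_\tau$ converges in $\Dom(L)$. Its first and second derivatives may therefore be computed under the integral sign, almost everywhere. Integration by parts in $t$ gives
\begin{equation}\label{eq:LV}
LV_\tau=\tau^{-3/2}u-\frac52\,\tau\int_0^\infty(t+\tau)^{-7/2}T_tu\dd t\ge-\frac5{2\tau}V_\tau .
\end{equation}
The function $f-g$ is bounded and has mean zero, so $\|T_t(f-g)\|_4\le e^{-t/2}\|f-g\|_\infty$. Hence $u-\bar u=\pi^{-1/2}\int_0^\infty T_t(f-g)\,t^{-1/2}\dd t$ belongs to $L^4$. By \eqref{eq:D} with $q=4$ we have $\|\nabla T_tu\|_4\le Ct^{-1/2}\|u\|_4$, and so $\nabla V_\tau\in L^4$.

\emph{Step 2: Truncation.} Let $\psi\in C^2(\R)$ be concave and nondecreasing, with $\psi(r)=r$ for $r\le C_0\lambda$ and $\psi$ constant for $r\ge2C_0\lambda$. By Step 1 and the chain rule, $h_\tau:=\psi(V_\tau)$ belongs to $\Dom(L)$. By \eqref{eq:LV},
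\[
Lh_\tau=\psi'(V_\tau)LV_\tau-\psi''(V_\tau)|\nabla V_\tau|^2\ge-\frac5{2\tau}V_\tau\ind_{\{V_\tau\le2C_0\lambda\}} .
\]
Since $Lh_\tau$ has mean zero, $\|Lh_\tau\|_1\le5m_\tau/\tau$. By \eqref{eq:contact} we have $h_\tau=V_\tau$, and hence $\nabla^2h_\tau=\nabla^2V_\tau$, almost everywhere on $\Omega^c$. Corollary \ref{cor:hessian} gives
\[
\gamma\big(\Omega^c\cap\{\tau|\nabla^2V_\tau|>\lambda\}\big)\le10\,m_\tau/\lambda .
\]
Let $E_0$ be the union of $\Omega$, of these sets for $\tau\in\D$, and of the null sets met above. Lemma \ref{lem:sum} gives $\gamma(E_0)\le C/\lambda$.

\emph{Step 3: Positivity.} Outside $E_0$ we use \eqref{eq:Q}, \eqref{eq:contact} and the inequality $\tau^2(t+\tau)^{-5/2}\kappa_t\le t^{-3/2}$ to obtain, for every $v$,
\[
\tau^2\int_0^\infty(t+\tau)^{-5/2}Q_t^vu\dd t\le\tau\,\partial_v^2V_\tau+\int_0^\infty T_tu\,\frac{\mathrm{d}t}{t^{3/2}}\le C\lambda .
\]
The integrand on the left is nonnegative, so $\int_\tau^{2\tau}Q^v_tu\dd t\le C\lambda\tau^{1/2}$. Also $\int_\tau^{2\tau}T_tu\dd t\le C\lambda\tau^{3/2}$ by \eqref{eq:contact}. The first bound in \eqref{eq:der} now follows from \eqref{eq:D} and the Cauchy--Schwarz inequality. The second follows from $|\partial_v^2T_tu|\le Q_t^vu+\kappa_tT_tu$.
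\end{proof}

\subsection{Transfer to the Datum}
We can now prove the bounds on $f$ needed in the next section.

\begin{theorem}[Maximal Moment Estimates]\label{thm:moments}
Let Assumption \ref{ass:data} hold. There is a set $E$ with $\gamma(E)\le C/\lambda$ outside which
\begin{equation}\label{eq:all}
\cA f+\cD f+\cQ f+\cH f+\cT f\le C\lambda
\end{equation}
and
\begin{equation}\label{eq:log}
\int_1^\Theta T_tf\,\frac{\mathrm{d}t}t\le C(\lambda+\log\Theta)\qquad\text{for all }\Theta\ge1 .
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: A half derivative in time.} Fix $\beta\in C_c^\infty((1/2,4))$ with $0\le\beta\le1$ and $\beta=1$ on $[1,2]$. Set
\[
\eta(t):=\frac1{\sqrt\pi}\int_0^t\beta'(r)(t-r)^{-1/2}\dd r .
\]
This function is bounded and vanishes for $t\le1/2$. For $t>4$ it equals $-(2\sqrt\pi)^{-1}\int\beta(r)(t-r)^{-3/2}\dd r$. Thus
\begin{equation}\label{eq:eta}
|\eta(t)|\le Ct^{-3/2}\ind_{\{t\ge1/2\}},\qquad\eta\le C\,\ind_{[1/2,4]} .
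\end{equation}
The Laplace transforms satisfy $\hat\eta(z)=\sqrt z\,\hat\beta(z)$ for $z\ge0$. By the spectral theorem,
\begin{equation}\label{eq:transfer}
\int_0^\infty\beta(t/\tau)\,T_tf\dd t=\int_0^\infty\beta(t/\tau)\,T_tg\dd t+\tau^{-1/2}\int_0^\infty\eta(t/\tau)\,T_tu\dd t,
\end{equation}
and all three integrals converge in $\Dom(L)$.

\emph{Step 2: The exceptional set.} Define
\[
G_1:=\int_0^\infty|T_tg-1|\dd t,\qquad
G_2:=\Big(\sum_{\tau\in\D}\Big|\nabla^2\!\int_0^\infty\!\beta(t/\tau)T_tg\dd t\Big|^2\Big)^{1/2},\qquad
G_3:=T_*|\nabla L^{-1/2}g| .
\]
Each has $L^2$ norm at most $C\|g\|_2\le C\sqrt\lambda$. This follows from \eqref{eq:facts} and \eqref{eq:stein}, together with $\sup_{z\ge0}\sum_{\tau\in\D}(\tau z\hat\beta(\tau z))^2\le C$ in the case of $G_2$. The function $h:=\int_1^\infty(T_tf-1)\dd t$ belongs to $\Dom(L)$, and $\|Lh\|_1=\|T_1f-1\|_1\le2$. Put
\[
E:=E_0\cup\{G_1+G_2+G_3>\lambda\}\cup\{|\nabla^2h|>\lambda\},
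\]
enlarged by the countably many null sets on which the relations used below may fail. Chebyshev's inequality and Corollary \ref{cor:hessian} give $\gamma(E)\le C/\lambda$. From now on we work outside $E$, with $\tau\in\D$.

\emph{Step 3: Averages.} By \eqref{eq:transfer} and the second bound in \eqref{eq:eta},
\[
\int_\tau^{2\tau}T_tf\,\frac{\mathrm{d}t}t\le C\int_{\tau/2}^{4\tau}T_tg\,\frac{\mathrm{d}t}t+C\int_{\tau/2}^{4\tau}T_tu\,\frac{\mathrm{d}t}{t^{3/2}} .
\]
Since $g\le\lambda$, this and \eqref{eq:contact} give $\cA f\le C\lambda$. Summing instead over $1\le\tau\le\Theta$ and using $T_tg\le1+|T_tg-1|$, we obtain the bound $C(\log(8\Theta)+G_1+\lambda)$. This proves \eqref{eq:log}.

\emph{Step 4: Second moments.} Since $Q_t^vf\ge0$, we deduce from \eqref{eq:Q}, \eqref{eq:transfer}, \eqref{eq:eta} and \eqref{eq:der} that
\[
\int_\tau^{2\tau}Q_t^vf\dd t\le\int_0^\infty\beta(t/\tau)\big(\partial_v^2T_tf+\kappa_tT_tf\big)\dd t
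\le G_2+C\lambda\tau^{-1/2}\sum_{j\ge-1}2^{-3j/2}(2^j\tau)^{1/2}+C\cA f .
\]
Hence $\cQ f\le C\lambda$, and $\cD f\le C\lambda$ by Lemma \ref{lem:moments}. Because $\kappa_t$ decays exponentially, we also have
\[
\int_1^\infty Q_t^vf\dd t=\partial_v^2h+\int_1^\infty\kappa_tT_tf\dd t\le\lambda+C\cA f,
\]
so that $\cH f\le C\lambda$.

\emph{Step 5: Time truncations.} We have $L^{-1/2}f=L^{-1/2}g+u-\bar u$ and $|\nabla P_{\sqrt\tau}L^{-1/2}g|\le G_3$. Splitting \eqref{eq:poisson} into the intervals $[2^j\tau,2^{j+1}\tau]$ and using \eqref{eq:der}, we find
\[
|\partial_vP_{\sqrt\tau}u|\le C\lambda\sum_{j\in\mathbb Z}2^{-j/2}\exp(-2^{-j}/8)\le C\lambda .
\]
Lemma \ref{lem:smooth} now gives $\cT f\le C\lambda$.
\end{proof}

\section{Spatial Truncations}
In this section we bound $\cR_*$ by the quantities just estimated. For an interval $J\subset(0,\infty)$ write
\[
I_\varepsilon(J)(x):=\int_J\int_{|x-y|>\varepsilon}S_t(x,y)M_t(x,y)f(y)\dd\gamma(y)\,\frac{\mathrm{d}t}{\sqrt t}.
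\]
By Lemma \ref{lem:conv} below, $\sqrt\pi\,\cR_\varepsilon f=I_\varepsilon((0,\infty))$.

\subsection{Short Times}
For fixed $x$ put $r_t:=(nt+t^2|x|^2)^{1/2}$. This function increases from $0$ to $\infty$, and $r_{kt}\ge\sqrt k\,r_t$ for $k\ge1$. The next lemma shows that the kernel is concentrated at the times when $r_t$ is comparable to $|x-y|$.

\begin{lemma}[Kernel Domination]\label{lem:kernel}
There is an absolute constant $A\ge1$ such that, for $a,b\in(0,1]$:
\begin{enumerate}[label={(\textit{\roman*})}, leftmargin=*]
\item if $|x-y|\ge Ar_{4a}$, then $\int_0^a|S_t|M_t\,t^{-1/2}\dd t\le CM_{t'}$ for every $t'\in[2a,4a]$;
\item if $|x-y|\le r_{b/4}/A$, then $\int_b^1|S_t|M_t\,t^{-1/2}\dd t\le CM_{t'}$ for every $t'\in[b/4,b/2]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\xi:=y-x$. Inserting $y-\rho x=\xi+(1-\rho)x$ in \eqref{eq:mehler} and differentiating, we obtain
\[
\partial_t\log M_t=-n\kappa_t+\frac{\kappa_t}{\sigma^2}|\xi|^2-\frac\rho{(1+\rho)^2}\big(\xi\cdot x+|x|^2\big).
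\]
For $0<t\le4$ the quantities $t\kappa_t$, $t^2\kappa_t/\sigma^2$ and $\rho/(1+\rho)^2$ lie between two positive absolute constants, and $t^2|\xi\cdot x|\le4|\xi|r_t$. If $A$ is large enough, it follows that for such $t$
\begin{equation}\label{eq:slope}
\partial_t\log M_t\ge c\,\frac{|\xi|^2}{t^2}\quad\text{if }|\xi|\ge Ar_t,\qquad
\partial_t\log M_t\le-c\,\frac{r_t^2}{t^2}\quad\text{if }|\xi|\le r_t/A .
\end{equation}
In the same range, $|S_t|\le C(|\xi|+r_t)/t$.

In case (\textit{i}), the first inequality in \eqref{eq:slope} holds on $(0,4a]$. Thus $M_t\le e^{-c|\xi|^2/t}M_{t'}$ for $t\le a$, and the integral is at most
\[
CM_{t'}\int_0^\infty|\xi|\,t^{-3/2}e^{-c|\xi|^2/t}\dd t\le CM_{t'} .
\]

In case (\textit{ii}), the second inequality holds on $[b/4,1]$. Put $N_t:=r_t^2/t=n+t|x|^2$. For $b\le t\le1$ we have $t\ge2t'$, and so
\[
\int_{t'}^t\frac{r_s^2}{s^2}\dd s=n\log\frac t{t'}+(t-t')|x|^2\ge\max\Big(\frac{N_t}2,\ \log\frac tb\Big).
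\]
Hence $M_t\le e^{-cN_t}(b/t)^cM_{t'}$. Since $|S_t|t^{-1/2}\le C\sqrt{N_t}/t$, the integral is at most $CM_{t'}\int_b^1(b/t)^c\dd t/t\le CM_{t'}$.
\end{proof}

A first consequence is that the truncations are defined everywhere for integrable data.

\begin{lemma}[Absolute Convergence]\label{lem:conv}
For fixed $n$, $x$ and $\varepsilon>0$,
\[
\sup_{y:\,|x-y|>\varepsilon}\ \int_0^\infty|S_t|M_t\,\frac{\mathrm{d}t}{\sqrt t}<\infty .
\]
Consequently $f\mapsto\cR_\varepsilon f(x)$ is continuous on $L^1$, the map $\varepsilon\mapsto\cR_\varepsilon f(x)$ is continuous, and $\cR_*f$ is measurable.
\end{lemma}

\begin{proof}
Choose $a\in(0,1]$ with $Ar_{4a}\le\varepsilon$. The integral over $(0,a)$ is at most $CM_{2a}(x,y)$, which is bounded in $y$ by the second formula in \eqref{eq:mehler}. For $t\ge a$, that formula and \eqref{eq:lawx} bound the integrand by $\rho|y|e^{-(\rho|y|-|x|)^2/2}+\rho^2$, up to a factor depending only on $n$, $x$ and $a$. The integral of this function in $t$ is at most $\sqrt{2\pi}+1$.
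\end{proof}

We can now estimate the contribution of short times.

\begin{proposition}[Short-Time Comparison]\label{prop:short}
If $f\ge0$ is bounded, then $|I_\varepsilon((0,1))|\le C(\cA f+\cD f+\cT f)$ for every $\varepsilon>0$.
\end{proposition}

\begin{proof}
Fix $x$ and define $\tau$ by $r_\tau=\varepsilon$. Set $a:=\min(1,\tau/(4A^2))$ and $b:=\min(1,4A^2\tau)$.

Since $Ar_{4a}\le\varepsilon$, we may average Lemma \ref{lem:kernel}(\textit{i}) over $t'$ and get $|I_\varepsilon((0,a))|\le C\cA f$. Since $b/a\le16A^4$, we have $|v\cdot I_\varepsilon((a,b))|\le\int_a^bD_t^vf\,t^{-1/2}\dd t\le C\cD f$ for every $v$.

If $b<1$, write
\[
I_\varepsilon((b,1))=\int_b^1\nabla T_tf\,\frac{\mathrm{d}t}{\sqrt t}-\int_b^1\int_{|x-y|\le\varepsilon}S_tM_t\,f(y)\dd\gamma(y)\frac{\mathrm{d}t}{\sqrt t}.
\]
The first term has length at most $2\cT f$. Because $r_{b/4}\ge A\varepsilon$, Lemma \ref{lem:kernel}(\textit{ii}) bounds the second by $C\cA f$.
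\end{proof}

\subsection{Long Times}
For long times we make no use of the shape of the truncation. Instead, each point $y$ contributes significantly to a ball of radius $R$ only during a time of order $\log R$.

\begin{proposition}[Long-Time Estimate]\label{prop:long}
Let $f\ge0$ be bounded with $\|f\|_1=1$, and let $R\ge e\sqrt n$ and $\Theta\ge1$. There are functions $W,X\ge0$ with $\|W\|_1\le1$ and $\|X\|_1\le C\Theta^{-1}\log R$ such that, for all $\varepsilon>0$,
\[
|I_\varepsilon((\Theta,\infty))|\le W+(X\,\cH f)^{1/2}\qquad\text{on }\{|x|\le R\}.
\]
\end{proposition}

\begin{proof}
Put $t_y:=\log(|y|+e\sqrt n)\ge1$ and
\[
W(x):=\iint_{t>t_y}|S_t|M_t\,f(y)\dd\gamma(y)\dd t,\qquad
X(x):=\ind_{\{|x|\le R\}}\iint_{\Theta<t\le t_y}M_t\,f(y)\dd\gamma(y)\frac{\mathrm{d}t}t .
\]
The pointwise bound follows from \eqref{eq:CS}. Since $\kappa_t\le1$ for $t\ge1$, \eqref{eq:lawx} gives
\[
\int_{t_y}^\infty\int|S_t|M_t\dd\gamma(x)\dd t\le e^{-t_y}\big(|y|+\sqrt n\big)\le1,
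\]
and so $\|W\|_1\le1$.

To bound $\|X\|_1$, it suffices by \eqref{eq:lawx} to show that $\int_0^{t_y}\Prob(|\rho y+\sigma Z|\le R)\dd t\le C\log R$ for every $y$. The times $t\in(0,t_y]$ with $\rho|y|\le2R$ form an interval of length at most $\log(3R)$. If $\rho|y|>2R$, the event forces the component of $Z$ along $y$ to exceed $\rho|y|/2$ in absolute value, which has probability at most $4(\rho|y|)^{-2}$. The integral of this bound over such times is at most $1/(2R^2)$.
\end{proof}

\subsection{Intermediate Times}
Put $n_0:=15^{16}$ and $\Sigma:=\{x:\big||x|^2-n\big|\le n^{3/4}\}$. By Chebyshev's inequality, $\gamma(\Sigma^c)\le2/\sqrt n$. For $x\in\Sigma$, the distance $|x-y|$ essentially determines $t$ up to a bounded error, as long as $t$ is at most a small multiple of $\log n$.

\begin{proposition}[Intermediate-Time Comparison]\label{prop:mid}
Let $n\ge n_0$ and $\Theta:=\frac1{16}\log n$, and let $f\ge0$ be bounded with $\|f\|_1=1$. There is a function $Y\ge0$ with $\|Y\|_1\le C$ such that, for all $\varepsilon>0$,
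\[
|I_\varepsilon((1,\Theta))|\le2\cT f+2\cD f+2(Y\,\cH f)^{1/2}\qquad\text{on }\Sigma .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: Atypical pairs.} For $1<t<\Theta$ let
\[
\mathcal N_t:=\big\{(x,y):\ \big||x-y|^2-2n(1-\rho)\big|>n\rho\big\}.
\]
We claim that, for every $y\in\R^n$,
\begin{equation}\label{eq:atypical}
\int_\Sigma\ind_{\mathcal N_t}(x,y)M_t(x,y)\dd\gamma(x)\le\frac3{\sqrt n}.
\end{equation}
Write $x=\rho y+\sigma Z$ as in \eqref{eq:lawx}. With probability at least $1-3/\sqrt n$ we have both $\big||Z|^2-n\big|\le n^{3/4}$ and $|y\cdot Z|\le n^{1/4}|y|$. Suppose that these inequalities hold and that $x\in\Sigma$. Then $\rho|y|\le|x|+|Z|\le3\sqrt n$. The identity
\[
|x|^2-n=\rho^2(|y|^2-n)+2\rho\sigma\,y\cdot Z+\sigma^2(|Z|^2-n)
\]
therefore gives $\rho^2\big||y|^2-n\big|\le8n^{3/4}$. Consequently the quantity
\[
|x-y|^2-2n(1-\rho)=(1-\rho)^2(|y|^2-n)-2(1-\rho)\sigma\,y\cdot Z+\sigma^2(|Z|^2-n)
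\]
has absolute value at most $15\rho^{-2}n^{3/4}$. This is at most $n\rho$, because $\rho^3\ge n^{-3/16}$ and $n^{1/16}\ge15$. Hence $(x,y)\notin\mathcal N_t$, which proves \eqref{eq:atypical}. It follows that
\[
Y(x):=\ind_\Sigma(x)\int_1^\Theta\int\ind_{\mathcal N_t}M_t\,f(y)\dd\gamma(y)\frac{\mathrm{d}t}t
\]
satisfies $\|Y\|_1\le3n^{-1/2}\log\Theta\le C$.

\emph{Step 2: The comparison.} Outside $\mathcal N_t$ we have $n(2-3\rho)\le|x-y|^2\le n(2-\rho)$. Given $\varepsilon$, put $\theta:=2-\varepsilon^2/n$ and split $(1,\Theta)$ into the three possibly empty intervals
\[
J_1:=\{\rho\ge\theta\},\qquad J_2:=\{\theta/3\le\rho<\theta\},\qquad J_3:=\{\rho<\theta/3\}.
\]
Let $x\in\Sigma$. For $t\in J_1$, the condition $|x-y|>\varepsilon$ implies $(x,y)\in\mathcal N_t$, so $|I_\varepsilon(J_1)|\le(Y\cH f)^{1/2}$ by \eqref{eq:CS}. The interval $J_2\subset(1,\infty)$ has length at most $\log3$, so it lies in some $[\tau,4\tau]$, and $|I_\varepsilon(J_2)|\le2\cD f$. For $t\in J_3$, the condition $|x-y|\le\varepsilon$ implies $(x,y)\in\mathcal N_t$. Hence $I_\varepsilon(J_3)$ differs by at most $(Y\cH f)^{1/2}$ from $\int_{J_3}\nabla T_tf\,t^{-1/2}\dd t$, whose length is at most $2\cT f$.
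\end{proof}

\subsection{The Maximal Inequalities}
Combining the three ranges of time gives our main result.

\begin{theorem}[Dimension-Free Weak-Type Estimate]\label{thm:main}
There is an absolute constant $C$ such that, for every $n\ge1$, every $f\in L^1(\R^n,\gamma)$ and every $\lambda>0$,
\[
\gamma\{x\in\R^n:\ \cR_*f(x)>\lambda\}\le\frac C\lambda\,\|f\|_1 .
\]
\end{theorem}

\begin{proof}
If $f_k\to f$ in $L^1$, then $\cR_*f\le\liminf_k\cR_*f_k$ everywhere, by Lemma \ref{lem:conv}. By Fatou's lemma, sublinearity and homogeneity, we may therefore assume that $f\ge0$ is bounded and $\|f\|_1=1$. Since $\gamma$ is a probability measure, it suffices to show that for each $\lambda\ge2$ we have $\cR_*f\le C\lambda$ outside a set of measure $C/\lambda$.

Let $E$ be the set of Theorem \ref{thm:moments}. Outside $E$, Proposition \ref{prop:short} gives $|I_\varepsilon((0,1))|\le C\lambda$ for all $\varepsilon$. For the remaining times we distinguish two cases.

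\emph{Case 1: $n\le\max(n_0,\lambda^2)$.} Apply Proposition \ref{prop:long} with $R:=e\sqrt{n\lambda}$ and $\Theta:=\log R$. The set
\[
E\cup\{|x|>R\}\cup\{W+X>\lambda\}
\]
has measure at most $C/\lambda$, and outside it $|I_\varepsilon((\Theta,\infty))|\le C\lambda$. In the present case $\log\Theta\le C\lambda$, so \eqref{eq:CS} and \eqref{eq:log} give
\[
|I_\varepsilon((1,\Theta))|^2\le\cH f\int_1^\Theta T_tf\,\frac{\mathrm{d}t}t\le C\lambda^2 .
\]

\emph{Case 2: $n>\max(n_0,\lambda^2)$.} Apply Propositions \ref{prop:long} and \ref{prop:mid} with $R:=e\sqrt n$ and $\Theta:=\frac1{16}\log n$. Then $\|X\|_1\le C$, $\Sigma\subset\{|x|\le R\}$ and $\gamma(\Sigma^c)\le2/\lambda$. The set
\[
E\cup\Sigma^c\cup\{W+X+Y>\lambda\}
\]
has measure at most $C/\lambda$. Outside it, \eqref{eq:all} and the two propositions give $|I_\varepsilon((1,\infty))|\le C\lambda$.

In both cases the exceptional set does not depend on $\varepsilon$, and the theorem follows.
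\end{proof}

For $p>1$, H\"older's inequality can take the place of the obstacle problem.

\begin{theorem}[Dimension-Free $L^p$ Estimate]\label{thm:Lp}
For $1<p<\infty$, every $n\ge1$ and every $f\in L^p(\R^n,\gamma)$, we have $\|\cR_*f\|_p\le C_p\|f\|_p$.
\end{theorem}

\begin{proof}
As before, we may assume that $f\ge0$ is bounded. Put $q:=(1+p)/2$ and $F:=(T_*(f^q))^{1/q}$. By \eqref{eq:D} and Jensen's inequality,
\[
\cA f+\cD f+|I_\varepsilon((1,\infty))|\le C_pF .
\]
Lemma \ref{lem:smooth} gives $\cT f\le\sqrt\pi\,T_*|\cR f|+C_pF$. By Proposition \ref{prop:short}, therefore, $\cR_*f\le C\,T_*|\cR f|+C_pF$ almost everywhere. We conclude by \eqref{eq:stein}, applied in $L^p$ and $L^{p/q}$, and by Meyer's inequality $\|\cR f\|_p\le C_p\|f\|_p$ \cite{Me,Pi}.
\end{proof}

\section{Example: An Anisotropic Gaussian Measure}\label{sec:example}
We finish by showing that Theorem \ref{thm:main} has no analogue that is uniform in the covariance. For $\omega\ge1$ let $\gamma_\omega$ be the centered Gaussian measure on $\R^2$ with covariance $\operatorname{diag}(1,1/\omega)$, and let $L_\omega:=-\Delta+x_1\partial_1+\omega x_2\partial_2$. With $M_t$ now denoting the one-dimensional Mehler kernel, $e^{-tL_\omega}$ has kernel
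\[
M_t(x_1,y_1)\,M_{\omega t}(\sqrt\omega\,x_2,\sqrt\omega\,y_2)
\]
with respect to $\gamma_\omega$. Define $K^\omega$ and $\cR^\omega_*$ from this kernel as in the introduction. The untruncated transform $\nabla L_\omega^{-1/2}$ has weak-type norm at most $2$ for every $\omega$, by the local estimate in \cite[Section 3.2]{BHV}.

\begin{proposition}[Failure of Uniformity in the Covariance]
For $\omega\ge144^4$, the norm of $\cR^\omega_*$ from $L^1(\gamma_\omega)$ to $L^{1,\infty}(\gamma_\omega)$ is at least $c\log\omega$.
\end{proposition}

\begin{proof}
Put $N:=\omega^{1/4}$. Let $f$ be the density, with respect to $\gamma_\omega$, of the uniform probability measure on
\[
\Pi:=\{y:\ 0<y_1<1,\ |y_2-N(1+y_1)|<1\}.
\]
Under this measure $y_1$ is uniform on $(0,1)$. The rectangle $U:=(0,\frac12)\times(-\omega^{-1/2},\omega^{-1/2})$ satisfies $\gamma_\omega(U)\ge c$.

Fix $x\in U$ and take $\varepsilon:=N(1+x_1)+3$. For $y\in\Pi$ we have $\big||x-y|-N(1+y_1)\big|\le3$. Writing $d:=y_1-x_1$, we see that $|x-y|>\varepsilon$ implies $d>0$, and that $d>6/N$ implies $|x-y|>\varepsilon$. When $d>0$ we have $y_1-\rho x_1\ge d$, so the integrand defining the first component $K^\omega_1(x,y)$ is positive for all $t$.

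Now let $d>6/N$ and $t\in[d^2,2d^2]$. Then $d\le y_1-\rho x_1\le3d$, and $\sigma$ is comparable to $d$. Hence $S_t(x_1,y_1)\ge c/d$ and $M_t(x_1,y_1)\ge c/d$. Moreover $\omega t\ge36\sqrt\omega$, so $e^{-\omega t}\sqrt\omega\,|y_2|\le1$. The second formula in \eqref{eq:mehler} then gives $M_{\omega t}(\sqrt\omega x_2,\sqrt\omega y_2)\ge c$. Integrating over these $t$, we find $K^\omega_1(x,y)\ge c/d$. Therefore
\[
\cR^\omega_*f(x)\ge c\int_{6/N}^{1/2}\frac{\mathrm{d}s}s=c\log\frac N{12}\ge c\log\omega\qquad\text{for all }x\in U .
\]
Since $\|f\|_{L^1(\gamma_\omega)}=1$, the claim follows.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BHV} R.~Ba\~nuelos, M.~Hormozi, and A.~Volberg. The Br\'ezis--Strauss decomposition and its applications. arXiv:2612.06870, 2026.
\bibitem{BL} A.~Bensoussan and J.-L.~Lions. \emph{Applications of Variational Inequalities in Stochastic Control}. North-Holland, 1982.
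\bibitem{Bo} V.~I.~Bogachev. \emph{Gaussian Measures}. American Mathematical Society, 1998.
\bibitem{BF} G.~Bolli and G.~Ferrari. Continuous differentiability of the value function for infinite-dimensional finite-horizon optimal stopping and related variational inequalities. arXiv preprint, 2026.
\bibitem{BS} H.~Br\'ezis and W.~A.~Strauss. Semi-linear second-order elliptic equations in $L^1$. \emph{J. Math. Soc. Japan}, 25, 1973.
\bibitem{CCLZ} F.~Chen, S.~Chewi, J.~Lu, and M.~S.~Zhang. Sharp Gaussian divergence and Bernstein--Markov inequalities. arXiv:2609.32851, 2026.
\bibitem{EL} R.~Eldan and J.~R.~Lee. Regularization under diffusion and anticoncentration of the information content. \emph{Duke Math. J.}, 167, 2018.
\bibitem{FGS} E.~B.~Fabes, C.~E.~Guti\'errez, and R.~Scotto. Weak-type estimates for the Riesz transforms associated with the Gaussian measure. \emph{Rev. Mat. Iberoamericana}, 10, 1994.
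\bibitem{GM} C.~E.~Guti\'errez and J.~Manfredi. A direct obstacle proof of a dimension-free weak-type $(1,1)$ bound for the Gaussian Riesz transforms. arXiv:2610.26478, 2026.
\bibitem{KW} M.~Kucharski and B.~Wr\'obel. A dimension-free estimate on $L^2$ for the maximal Riesz transform in terms of the Riesz transform. \emph{Math. Ann.}, 386, 2023.
\bibitem{Leb} The Lebesgue differentiation theorem in infinite dimensions. arXiv:2612.15441, 2026.
\bibitem{LS} H.~Lewy and G.~Stampacchia. On the smoothness of superharmonics which solve a minimum problem. \emph{J. Analyse Math.}, 23, 1970.
\bibitem{LMZ} J.~Liu, P.~Melentijevi\'c, and J.-F.~Zhu. $L^p$ norm of truncated Riesz transform and an improved dimension-free $L^p$ estimate for maximal Riesz transform. \emph{Math. Ann.}, 389, 2024.
\bibitem{Me} P.-A.~Meyer. Transformations de Riesz pour les lois gaussiennes. In \emph{S\'eminaire de Probabilit\'es XVIII}, Lecture Notes in Math. 1059. Springer, 1984.
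\bibitem{Mu} B.~Muckenhoupt. Hermite conjugate expansions. \emph{Trans. Amer. Math. Soc.}, 139, 1969.
\bibitem{OSS} Y.~Ouyang, D.~Spector, and C.~B.~Stockdale. A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform. arXiv preprint, 2026.
\bibitem{Pi} G.~Pisier. Riesz transforms: a simpler analytic proof of P.~A.~Meyer's inequality. In \emph{S\'eminaire de Probabilit\'es XXII}, Lecture Notes in Math. 1321. Springer, 1988.
\bibitem{SS} D.~Spector and C.~B.~Stockdale. The weak-type $(1,1)$ bound for the Hardy--Littlewood maximal function is $O(\sqrt n\log n)$. arXiv:2609.05377, 2026.
\bibitem{St} E.~M.~Stein. \emph{Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}. Princeton University Press, 1970.
\end{thebibliography}

\end{document}
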